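\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gb}{\overline{g}}
\newcommand{\gh}{\widehat{g}}
\newcommand{\Sb}{\overline{S}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

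\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Extremal graphs and maximin surfaces]{Extremal graphs and maximin surfaces in asymptotically locally anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the asymptotic Plateau problem for spacelike surfaces with zero mean curvature vector in four-dimensional asymptotically locally anti-de Sitter spacetimes. We assume the null energy condition and a barrier in front of any singularity, but no symmetry or smallness. The surfaces are smooth, embedded, homologous to the prescribed boundary region, and locally area minimizing in an achronal slice, as Wall's maximin construction predicts. We also show that two untrapped surfaces enclose a closed extremal surface whose area is the maximin value. The main new tool is a Dirichlet problem in one higher dimension which selects the slice and the surface together.
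\end{abstract}

\maketitle

\section{Introduction}

Let $(N^4,g)$ be an asymptotically locally anti-de Sitter spacetime. By this we mean that $N$ is the interior of $\overline{N}=I\times\Sb$, where $I\ni0$ is an open interval and $\Sb$ is a compact connected $3$-manifold with boundary, and that
\begin{equation}\label{eq:metric}
    g=\rho^{-2}\gb,\qquad \gb=-dt^2+\gamma_t.
\end{equation}
Here $\gamma_t$ is a smooth family of Riemannian metrics on $\Sb$, and $\rho$ is a smooth defining function for $I\times\partial S$ with $|d\rho|_{\gb}=1$ there. A splitting of this kind exists whenever the compactification is globally hyperbolic with timelike boundary and spatially compact \cite{AFS}. We identify $\Sb$ with $\{t=0\}$. We assume the \emph{null energy condition}, $\Ric(k,k)\geq0$ for all null vectors $k$.

A spacelike submanifold is \emph{extremal} if its mean curvature vector vanishes. Hubeny, Rangamani, and Takayanagi \cite{HRT}, extending \cite{RT}, proposed that the entanglement entropy of a region $A\subseteq\partial S$ is computed by an extremal surface which is asymptotic to $\partial A$ and homologous to $A$. We prove that such a surface exists.

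A \emph{slice} is the graph $\{t=f(x)\}$ of a Lipschitz function on $\Sb$ with $f=0$ on $\partial S$, which is achronal for $\gb$. Every slice lies in the \emph{Wheeler--DeWitt patch} $\cD$, the closed set of points of $I\times\Sb$ which are not timelike related to $\partial S$. Some condition is needed where $\cD$ fails to be compact, since the maximin construction can break down in an inflating region \cite[Section~3.4]{Wall}. We use barriers of the kind considered in \cite{Wall,EW}.

\begin{definition}\label{def:screened}
    The patch $\cD$ is \emph{screened} if there is a closed neighborhood $\cN$ of $\Sb$ such that $\cK:=\cN\cap\cD$ is compact and the following holds. Near each point of $\partial\cN\cap\cD$, the set $\cN$ is bounded by a smooth spacelike hypersurface whose outward unit normal $n$ satisfies $t\,dt(n)>0$, and $\dvg_Pn<0$ for every tangent $2$-plane $P$.
\end{definition}

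If $\cD$ is compact, one takes $\cN=I\times\Sb$ and there is nothing to check. The convexity condition holds on the level sets of the area radius near the singularity of Schwarzschild--anti-de Sitter space and on the homogeneous hypersurfaces of a nonflat Kasner metric, and it persists under small perturbations.

\begin{theorem}\label{thm:asymptotic}
    Let $(N^4,g)$ be asymptotically locally anti-de Sitter, satisfy the null energy condition, and have a screened patch. Let $A\subseteq\partial S$ be the closure of an open set. Then there are a slice $M\subseteq\cK$ and a closed region $E\subseteq M\cap N$, with relative boundary $\Sigma$, such that
    \begin{enumerate}[label=\textup{(\alph*)}]
        \item $\Sigma$ is a smooth, complete, properly embedded, spacelike extremal surface in $(N,g)$;
        \item $\partial_\infty E=A$ and $\partial_\infty\Sigma=\partial A$;
        \item $\Sigma$ minimizes area in $M$ under compactly supported changes of $E$.
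    \end{enumerate}
\end{theorem}

Here $\partial_\infty$ denotes the set of limit points on the conformal boundary. In (c), the competitors are regions of $M$ whose projections to $S$ have smooth boundary, and their boundary areas are computed with the induced, possibly degenerate, metric.

The same method gives a result which does not involve conformal infinity. Let $\Sb$ now be a compact connected smooth domain in a spacelike Cauchy surface of a globally hyperbolic spacetime. By \cite{BS}, the metric has the form \eqref{eq:metric} with $\rho>0$ and $\Sb\subseteq\{t=0\}$, so the preceding definitions apply. The boundary $\partial S$ is \emph{untrapped} if its future and past outward null expansions are both positive. Suppose that $\partial S$ is divided into two nonempty unions of components $\partial_-S$ and $\partial_+S$. A closed surface in a slice \emph{separates} if it is the relative boundary of a closed region of that slice which contains a neighborhood of $\partial_-S$ and misses $\partial_+S$.

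\begin{theorem}\label{thm:closed}
    Let $(N^4,g)$ be globally hyperbolic and satisfy the null energy condition. If $\partial S=\partial_-S\sqcup\partial_+S$ is untrapped and $\cD$ is screened, then there is a smooth closed embedded spacelike extremal surface $\Sigma$ which separates. It has the least area among separating extremal surfaces, and
    \[
        |\Sigma|=\sup_{M'}\ \inf\{|\Gamma|:\Gamma\text{ separates in }M'\},
    \]
    where $M'$ ranges over the smooth spacelike slices.
\end{theorem}

Both statements were predicted by Wall \cite{Wall}, who minimizes area on each slice and then maximizes over slices; see also \cite{MWW}. Wall notes that his arguments are not meant to meet the standard of a mathematical proof, and Akers--Engelhardt--Penington--Usatyuk \cite[Section~1]{AEPU} record that existence is not known rigorously in broad generality, even classically. The difficulty is that a maximizing slice is a priori only Lipschitz and may be partly null. Its induced metric is then measurable and degenerate, so the regularity theory of area minimizers is unavailable. We know of no earlier proof of Theorem \ref{thm:asymptotic} or Theorem \ref{thm:closed}.

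On a fixed Riemannian slice the problem is much better understood. Anderson solved the asymptotic Plateau problem in hyperbolic space \cite{Anderson}. Wood \cite{Wood}, whose paper is our starting point, extended this to asymptotically locally hyperbolic manifolds and related it to the minimizing step of the maximin construction. This produces extremal surfaces when the slice is totally geodesic, but on a general slice it makes only one of the two components of the mean curvature vanish. The existence theorems of Andersson--Metzger \cite{AM} and Eichmair \cite{Eichmair} for marginally outer trapped surfaces likewise solve one scalar equation in a given slice. When all normal directions are timelike there is the theory of maximal submanifolds \cite{BartnikSimon,Bartnik84,Bartnik88,Li}. Our problem is a system with an indefinite normal bundle, and its solutions are saddle points of area with infinite index and coindex.

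We add a spatial direction $z$ and look for a three-dimensional extremal graph in $(N\times\R,g+dz^2)$. Such a graph consists of a slice $M$ and a function $u$ on $M$ which together are critical for $\int_M\sqrt{1+|\nabla^Mu|^2}$. As the boundary values of $u$ tend to $-\infty$ on $A$ and to $+\infty$ off $A$, suitable translates converge to a cylinder $\Sigma\times\R$. Forcing a graph to blow up in this way is an idea from the study of Jang's equation \cite{SY,AM,Eichmair}. Here the slice is one of the unknowns, and the main task is to keep it from becoming null. Under the strict null energy condition we do this by an integral estimate which combines Bartnik's weights \cite{Bartnik88} with the method of Schoen--Simon--Yau \cite{SSY}. A second, two-dimensional, estimate removes strictness, so that vacuum spacetimes are included.

Section \ref{sec:preliminaries} introduces null frames and extremal graphs. Section \ref{sec:interior} proves the interior estimate, and Section \ref{sec:dirichlet} solves the compact Dirichlet problem. Section \ref{sec:barriers} controls the solutions near conformal infinity. Section \ref{sec:limit} takes the limits and proves both theorems.

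\section{Preliminaries}\label{sec:preliminaries}

We refer to the settings of Theorems \ref{thm:asymptotic} and \ref{thm:closed} as the \emph{asymptotic case} and the \emph{compact case}. Let $\pi(t,x)=x$. On $\cK$, the function $|t|$ is bounded by a multiple of the $\gamma_0$-distance to $\partial S$. In particular $|t|\leq C\rho$ on $\cK$, and $\partial\cN\cap\cD$ is a compact subset of $N$.

Ambient tensors are measured in the Riemannian metric $\gh=\rho^{-2}(dt^2+\gamma_t)$, or in $\gh+dz^2$ on $N\times\R$. On a neighborhood of $\cK\cap N$ of fixed width, $\gh$ has bounded geometry, and $g$, $g^{-1}$ are bounded with all their $\gh$-covariant derivatives. In Sections \ref{sec:preliminaries}--\ref{sec:dirichlet}, $g$ may be any metric in the given conformal class with such bounds, and constants depend on these bounds. The symbols $\nabla$, $\dvg$, $\Delta$, and the norms of tensors on a submanifold refer to the induced metric, while $\overline\nabla$, $\Hess$, $\Box$, and $R$ are ambient. On an extremal submanifold with tangent plane $P$ we have $\Delta F=\tr_P\Hess F$.

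Let $P$ be a spacelike plane of codimension two with orthonormal basis $e_i$. Its \emph{tilt} $\Lambda$ is the largest $\gh$-length of a $g$-unit vector in $P$. Let $\ell_+$ and $\ell_-$ be future and past null normals with $g(\ell_+,\ell_-)=1$, and set $\alpha_\pm=|\ell_\pm|$. We call $h$ a \emph{uniform time function} on a set if it is bounded in $C^3$ and $g(dh,dh)\leq-c<0$ there. The numbers $dh(\ell_\pm)$ then have opposite signs, and $v_\pm:=|dh(\ell_\pm)|$ satisfy
\begin{equation}\label{eq:tilt}
    v_\pm\simeq\alpha_\pm,\qquad 2v_+v_-=|\nabla h|^2-g(dh,dh),\qquad \Lambda^2\simeq\alpha_+\alpha_-\simeq1+|\nabla h|^2.
\end{equation}

\begin{lemma}\label{lem:algebra}
    \begin{enumerate}[label=\textup{(\alph*)}]
        \item If the vectors of a $g$-orthonormal frame have length at most $a$, the components in that frame of a tensor $R$ with the symmetries of curvature are $O(|R|a^2)$. A component of $R$ in the frame $e_i,\ell_\pm$ is $O(|R|\Lambda^2)$ if $\ell_+$ and $\ell_-$ occur equally often, and $O(|R|\Lambda\alpha_\pm)$ if $\ell_\pm$ occurs once and $\ell_\mp$ does not occur.
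        \item If $k$ is null, $|k|=1$, and $T$ is a symmetric form with $T(k,\cdot)=0$, then $|\tr_PT-\tr_gT|\leq C|T|\Lambda|k^\top|$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    A Lorentz matrix has singular values $\lambda,1,\ldots,1,\lambda^{-1}$ with $\lambda\geq1$, so its second exterior power has norm $\lambda$. Thus the bivectors of the frame have length $O(a)$. The rest of (a) follows by rescaling $\ell_\pm$ so that $\alpha_+=\alpha_-\simeq\Lambda$.

    A null vector $\ell$ is within distance $C(|\ell||g(k,\ell)|)^{1/2}$ of the line $\R k$, and $2|g(k,\ell_+)g(k,\ell_-)|=|k^\top|^2$. Since $\tr_gT-\tr_PT=2T(\ell_+,\ell_-)$, this proves (b).
\end{proof}

An \emph{optical function} $U$ is a smooth function with nonzero null gradient. Its Hessian annihilates its gradient, so on an extremal submanifold of codimension two we have locally
\begin{equation}\label{eq:optical}
    |\Delta U-\Box U|\leq C\Lambda|\nabla U|.
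\end{equation}
Recall that $\Box U$ is the expansion of the level sets of $U$ along $\overline\nabla U$.

On such a submanifold, define trace-free symmetric tensors $\chi_\pm$ and a one-form $\omega$ by $\overline\nabla_X\ell_\pm=\chi_\pm X\pm\omega(X)\ell_\pm$. The second fundamental form is $-\chi_+\ell_--\chi_-\ell_+$. Set
\[
    q=\langle\chi_+,\chi_-\rangle,\qquad |\chi|^2=|\chi_+|^2+|\chi_-|^2\geq2|q|,\qquad \kappa=\sum_ig(R(e_i,\ell_-)\ell_+,e_i)=O(\Lambda^2).
\]
On quantities which scale like $\ell_\pm$ we use the connection $D=\nabla\mp\omega$, extended to products by the Leibniz rule. The Codazzi equation is
\begin{equation}\label{eq:codazzi}
    D_i(\chi_\pm)_{jk}-D_j(\chi_\pm)_{ik}=g(R(e_i,e_j)\ell_\pm,e_k)=O(\Lambda\alpha_\pm).
\end{equation}

\begin{definition}
    Let $\Omega\subseteq\Sb\cap N$ be a compact smooth domain. An \emph{extremal graph} over $\Omega$ is an extremal submanifold
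    \[
        G=\{(f(x),x,u(x)):x\in\Omega\}\subset(N\times\R,\,g+dz^2),
    \]
    where $f$ and $u$ are smooth, $f=0$ on $\partial\Omega$, and $M=\{t=f(x)\}$ is spacelike and contained in $\cN$.
\end{definition}

Extend $f$ by zero. Along a future causal curve, $t-f$ is strictly increasing near any of its zeros, so the extended graph is an acausal slice. Hence $M$ lies in the compact set $\cK_\Omega$ of points of $\cK\cap\pi^{-1}(\Omega)$ which are not timelike related to $\partial\Omega$.

Let $n$ be the future unit normal of $M$ and $\nu$ the upward unit normal of $G$ in $M\times\R$. On $G$ we always take $\ell_\pm=(\nu\pm n)/\sqrt2$. Then
\[
    b:=g(\partial_z,\ell_+)=g(\partial_z,\ell_-)=\bigl(2+2|\nabla^Mu|^2\bigr)^{-1/2},\qquad 2b^2=1-|\nabla z|^2,\qquad\Delta z=0.
\]
We set
\[
    \beta_\pm=\nabla\log b\mp\omega,\qquad a=\alpha_++\alpha_-,\qquad Q=a+|\chi|+|\beta_+|+|\beta_-|.
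\]
Thus $c\leq\Lambda\leq Ca$, and $a\simeq|n|$ measures how close $M$ is to being null. The $\nu$-component of the equation says that the vector field
\begin{equation}\label{eq:flow}
    Y=\frac{\nabla^Mu}{\sqrt{1+|\nabla^Mu|^2}},\qquad |Y|=|\nabla z|<1,
\end{equation}
is divergence free on $M$. It plays the role of the flows in \cite{HH}.

\begin{lemma}\label{lem:volume}
    Let $\widehat B_r\subset\widehat B_{r+1}$ be concentric $\gh$-balls in $N$. For every $z_0$, the part of $G$ over $\widehat B_r$ with $|z-z_0|<2$ has volume at most $C(r)(1+|\partial\Omega\cap\widehat B_{r+1}|)$. Moreover, $\sqrt2\int_Gb=\vol(M)\leq C(\Omega)$.
\end{lemma}

\begin{proof}
    Let $\eta$ be a cutoff for the two balls, and test $\dvg_MY=0$ with $\eta$ times the truncation of $u-z_0$ to $[-2,2]$. This bounds the volume in question by $\int_M(\eta+2|\nabla^M\eta|)+2\int_{\partial M}\eta$. The volume element of $M$ is at most $C/a$ times its $\gh$-volume element, and $|\nabla^M\eta|\leq Ca$. Since $f$ is uniformly Lipschitz, both bounds follow.
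\end{proof}

\section{Interior estimates for extremal graphs}\label{sec:interior}

Throughout this section $G$ is an extremal graph. Translation in $z$ gives a positive solution of the linearized system, and a time function gives a subsolution.

\begin{lemma}\label{lem:identities}
    On $G$,
    \begin{equation}\label{eq:jacobi}
        \dvg\beta_\pm+|\beta_\pm|^2+q+\kappa+|\chi_\pm|^2+\Ric(\ell_\pm,\ell_\pm)=0.
    \end{equation}
    If $h$ is a uniform time function, $\phi_\pm=Dv_\pm/v_\pm$, and $y_\pm=|\chi_\pm|^2v_\mp/v_\pm$, then
    \begin{equation}\label{eq:boost}
        \dvg\phi_\pm\geq\tfrac1{16}|\phi_\pm|^2-q-\tfrac12y_\pm-C\Lambda^2.
    \end{equation}
\end{lemma}

\begin{proof}
    By symmetry we treat the upper sign. For an ambient vector field $X$, let $X_\pm=g(X,\ell_\pm)$. Then $D_iX_+=g(\overline\nabla_iX,\ell_+)+\chi_+(e_i,X^\top)$. Since $G$ is extremal,
    \[
        D_iD_iX_+=g(\overline\nabla^2_{ii}X,\ell_+)+2\chi_+^{ij}g(\overline\nabla_iX,e_j)+D_i(\chi_+)_{ij}(X^\top)^j-|\chi_+|^2X_--qX_+.
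    \]
    Take $X=\partial_z$, which is parallel and satisfies $R(\cdot,X)=0$. Since $X^\top=X-b(\ell_++\ell_-)$, the trace of \eqref{eq:codazzi} shows that the third term is $-b(\Ric(\ell_+,\ell_+)+\kappa)$. This gives \eqref{eq:jacobi}.

    Next take $X=\pm\overline\nabla h$, with the sign for which $X_+=v_+$ and $X_-=-v_-$. By \eqref{eq:tilt} and \eqref{eq:codazzi},
    \[
        \dvg\phi_++|\phi_+|^2=y_+-q+O\bigl(\Lambda^2+\Lambda\sqrt{y_+}\bigr).
    \]
    Because $\chi_+$ is trace free in dimension three, $|\chi_+\nabla h|^2\leq\frac23|\chi_+|^2\cdot2v_+v_-$. Hence $|\phi_+|\leq(\frac43y_+)^{1/2}+C\Lambda$. Now \eqref{eq:boost} follows from $\frac{17}{16}\cdot\frac43<\frac32$.
\end{proof}

The average of the two equations \eqref{eq:jacobi} is $\Delta b+(|\omega|^2+V)b=0$, where
\[
    V=q+\kappa+\tfrac12|\chi|^2+\tfrac12\Ric(\ell_+,\ell_+)+\tfrac12\Ric(\ell_-,\ell_-).
\]
As $b>0$, we obtain the stability inequality
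\begin{equation}\label{eq:stability}
    \int(|\omega|^2+V)\eta^2\leq\int|\nabla\eta|^2
\end{equation}
for Lipschitz functions $\eta$ with compact support in $G\setminus\partial G$. We use it in the following form.

\begin{lemma}\label{lem:integral}
    Let $w>0$. Suppose that a vector field $\xi$ and functions $e$, $Z$ satisfy, for one choice of sign,
    \[
        |\xi-(\nabla\log w\mp\omega)|\leq e,\qquad \dvg\xi\geq-\tfrac12|\xi|^2-Z.
    \]
    Then $\int\eta^2w^{3/2}(\frac32V-Z)\leq C\int w^{3/2}(|\nabla\eta|^2+\eta^2e^2)$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
    Let $\zeta=\nabla\log w$. Multiply the differential inequality by $\eta^2w^{3/2}$, integrate by parts, and add $\frac32$ times \eqref{eq:stability} for $\eta w^{3/4}$. The result is
    \[
        \int\eta^2w^{3/2}\Bigl(\tfrac32\langle\zeta,\xi\rangle-\tfrac12|\xi|^2+\tfrac32|\omega|^2-\tfrac{27}{32}|\zeta|^2+\tfrac32V-Z\Bigr)
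        \leq C\int w^{3/2}\bigl(|\nabla\eta|^2+|\eta||\nabla\eta|(|\zeta|+|\xi|)\bigr).
    \]
    Up to an error of size $e$, we have $\pm\omega=\zeta-\xi$. With this substitution the quadratic terms on the left become $\frac{21}{32}|\zeta|^2-\frac32\langle\zeta,\xi\rangle+|\xi|^2$. This form is positive definite because $\frac94<\frac{21}8$, so Young's inequality absorbs the error and the mixed terms.
\end{proof}

\begin{lemma}\label{lem:ssy}
    If $0\leq\eta\leq1$, then $\int\eta^4|\chi|^{7/2}\leq C\int_{\spt\eta}(|\nabla\eta|+a)^{7/2}$.
\end{lemma}

\begin{proof}
    We estimate $T:=\chi_+$. Let $w^2=|T|^2+\alpha_+^2$, and define $\xi$ by
    \[
        w^2\xi_i=T_{jk}D_jT_{ik}-T_{ik}D_jT_{jk}.
    \]
    By \eqref{eq:codazzi}, $w^2\xi=\langle T,DT\rangle+O(\Lambda w^2)$. Since $D\alpha_+=O(\Lambda w)$, it follows that $\xi=Dw/w+O(\Lambda)$. Moreover,
    \[
        D_i(w^2\xi_i)=|DT|^2+T_{jk}(D_iD_j-D_jD_i)T_{ik}+O(\Lambda^2w^2).
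    \]
    The curvature $d\omega$ does not contribute to the commutator, because it is paired with the symmetric tensor $T^2$. If $T$ is diagonal with entries $\lambda_i$, the Gauss equation shows that the commutator term is
    \[
        \sum_{i,j}\lambda_i(\chi_-)_{jj}(\lambda_i-\lambda_j)^2+O(\Lambda^2|T|^2)=-2q|T|^2+O(\Lambda^2|T|^2).
    \]
    By \eqref{eq:codazzi} again, $DT$ is within $O(\Lambda w)$ of a totally symmetric trace-free tensor. For such tensors the refined Kato inequality of \cite{SSY} holds with constant $\frac53$. Hence $|DT|^2\geq\frac85w^2|\xi|^2-C\Lambda^2w^2$. With $\theta=|T|^2/w^2\in[0,1]$, we conclude that
    \[
        \dvg\xi=w^{-2}D_i(w^2\xi_i)-2\langle\xi,Dw/w\rangle\geq-\tfrac12|\xi|^2-2\theta q-C\Lambda^2.
    \]
    Since $\frac32-|\frac32-2\theta|\geq\theta$,
    \[
        \tfrac32V-2\theta q\geq\tfrac12\theta|\chi|^2-Ca^2\geq\tfrac12w^2-Ca^2.
    \]
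    Lemma \ref{lem:integral}, with $\eta^2$ in place of $\eta$, gives $\int\eta^4w^{7/2}\leq C\int\eta^2w^{3/2}(|\nabla\eta|+a)^2$. H\"older's inequality finishes the proof.
\end{proof}

The exponent $\frac72$ exceeds the dimension of $G$, which allows us to pass to pointwise bounds. Balls $B_r(x)$ are intrinsic and are assumed not to meet $\partial G$.

\begin{lemma}\label{lem:regularity}
    \begin{enumerate}[label=\textup{(\alph*)}]
        \item Suppose that $Q\leq1/r$ on $B_r(x)$. After dilation by $1/r$, a neighborhood of $x$ of fixed size is a graph, in suitable coordinates, with uniform $C^k$ bounds for every $k$. The tensors $\chi_\pm$, $\beta_\pm$ have uniform $C^k$ bounds there. In particular $\vol B_s(x)\geq cs^3$ for $s\leq cr$.
        \item If $r^{1/2}\int_{B_r(x)}(a+|\chi|)^{7/2}\leq C_0$, then $Q(x)\leq C/r$, where $C$ depends on $C_0$.
    \end{enumerate}
\end{lemma}

\begin{proof}
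    Use the ambient normal coordinates at $x$ attached to the frame $e_i,\nu,n$, whose vectors have length at most $C/r$. Radial geodesics of coordinate length at most $cr$ have small $\gh$-length, so the parallel frames along them still have length at most $C/r$. By the bivector bound in the proof of Lemma \ref{lem:algebra}, the components of $\overline\nabla^kR$ in these frames are $O(r^{-k-2})$. The metric in normal coordinates is determined from these components by the Jacobi equation. After dilation it therefore has uniform $C^k$ bounds on a ball of fixed size.

    Along a geodesic of $G$ from $x$, a parallel tangent frame together with $\ell_\pm$ satisfies an ordinary differential equation whose coefficients are $\chi_\pm$, $\omega$, and the Christoffel symbols. Thus a neighborhood of $x$ of fixed size is a graph with small gradient and bounded second derivatives. Schauder estimates bound its higher derivatives. The normal field $\partial_z^\perp/b(x)$ is bounded in these coordinates, has $g$-length bounded below, and solves the linearized system. So its derivatives are bounded as well. It determines $\ell_\pm$ and $b/b(x)$, and (a) follows.

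    Suppose that (b) fails along a sequence with $rQ(x)\to\infty$. Let $y$ maximize $Q(y)(\frac r2-d(x,y))$. Then $rQ(y)\to\infty$, and after dilation by $Q(y)$ we have $Q(y)=1$ and $Q\leq2$ on balls about $y$ whose radii tend to infinity. By (a), a subsequence of the induced metrics converges smoothly, with $\chi_\pm$ and $\beta_\pm$, to a complete pointed $3$-manifold. The definitions give
    \begin{equation}\label{eq:lipschitz}
        |\nabla a|\leq CQ^2,
    \end{equation}
    so the rescaled functions $a+|\chi|$ are uniformly Lipschitz. The integrals of their $\frac72$ powers are at most $C_0(rQ(y))^{-1/2}$, so they tend to zero locally uniformly. All ambient curvature terms are $O(a^2)$. By the Gauss and Ricci equations and \eqref{eq:jacobi}, the limit is flat, $d\beta_\pm=0$, and $\dvg\beta_\pm+|\beta_\pm|^2=0$. On the universal cover $\R^3$, each $\beta_\pm$ is then the logarithmic gradient of a positive harmonic function, and so vanishes. This contradicts $Q(y)=1$.
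\end{proof}

We now bring in the strict null energy condition
\begin{equation}\label{eq:strict}
    \Ric(k,k)\geq\delta|k|^2\qquad\text{for null }k\in TN,
\end{equation}
with $\delta>0$. The projection of $\ell_\pm$ to $TN$ has $g$-square $-b^2\in[-\frac12,0]$, so it is within bounded distance of a null vector. Wherever \eqref{eq:strict} holds, we therefore have
\begin{equation}\label{eq:strict-product}
    \Ric(\ell_\pm,\ell_\pm)\geq c\alpha_\pm^2-C,
\end{equation}
with positive constants depending on $\delta$.

\begin{proposition}\label{prop:interior}
    Let $h$ be a smooth function which is a uniform time function on $M\cap\{h\geq0\}$, and assume \eqref{eq:strict} on that set. Suppose that $G_0=G\cap\{h>0,\ |z-z_0|<2\}$ does not meet $\partial G$. Then each point of $G\cap\{h\geq\eps,\ |z-z_0|\leq1\}$ satisfies $Q\leq C$ and has distance at least $1/C$ from $\partial G$. The constant depends only on $\delta$, $\eps$, an upper bound for $\vol(G_0)$, and the bounds for $g$ and $h$.
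\end{proposition}

\begin{proof}
    For a large number $m$, let $w_\pm=h^mv_\pm$ and $\xi_\pm=\phi_\pm+m\nabla h/h$. We have $|\phi_\pm|^2\geq\frac12m^2|\nabla h|^2/h^2-|\xi_\pm|^2$ and $|\Delta h|\leq C\Lambda^2$. Thus \eqref{eq:boost} gives
    \[
        \dvg\xi_\pm\geq-\tfrac12|\xi_\pm|^2-q-\tfrac12y_\pm+h^{-2}\Bigl(\bigl(\tfrac{m^2}{32}-m\bigr)|\nabla h|^2-Cm\Lambda^2\Bigr).
    \]
    By \eqref{eq:tilt}, we can fix $m$ so that the last term is at least $\frac32|\kappa|-Ch^{-2}$. Lemma \ref{lem:integral} then applies with $e=0$ and, by \eqref{eq:strict-product},
    \[
        \tfrac32V-Z_\pm\geq\tfrac12(|\chi|^2-y_\pm)+ca^2-Ch^{-2}.
    \]
    No cutoff is needed at $h=0$, where $w_\pm$ vanishes to high order. We add the two resulting inequalities and use
    \[
        \sum_\pm v_\pm^{3/2}y_\pm=|\chi_+|^2v_+^{1/2}v_-+|\chi_-|^2v_-^{1/2}v_+\leq|\chi|^2\bigl(v_+^{3/2}+v_-^{3/2}\bigr).
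    \]
    If the test function is the square of a cutoff $\eta(z)$ for $|z-z_0|<2$, we obtain
    \[
        \int_{G_0}\eta^4h^{3m/2}a^{7/2}\leq C\int_{G_0}\eta^2h^{3m/2-2}a^{3/2}\leq C\int_{G_0}\bigl(\eta^4h^{3m/2}a^{7/2}\bigr)^{3/7}.
    \]
    By H\"older's inequality the left side is bounded. Cutoffs depending on $h$ and $z$ have gradient $O(a)$, so Lemma \ref{lem:ssy} gives
    \[
        \int_{G_1}(a+|\chi|)^{7/2}\leq C,\qquad G_1=G\cap\{h>\tfrac\eps2,\ |z-z_0|<\tfrac32\}.
    \]

    Let $d$ be the minimum of $1$ and the intrinsic distance to $G\setminus G_1$. Lemma \ref{lem:regularity}(b) gives $Q\leq C/d$. We must still bound $d$ from below, since a nearly null curve is short. By \eqref{eq:lipschitz}, $a\geq a(x)/2$ on the ball of radius $ca(x)d(x)^2$ about $x\in G_1$. Lemma \ref{lem:regularity}(a) then yields $a^{7/2}(ad^2)^3\leq C$, that is, $a\leq Cd^{-12/13}$. We have $|\nabla h|+|\nabla z|\leq Ca$, so if $d(x)<1$, the functions $h$ and $z$ change by at most $Cd(x)^{1/13}$ along a shortest path from $x$ to $G\setminus G_1$. Hence $d\geq c$ at the points in the statement.
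\end{proof}

\begin{corollary}\label{cor:gap}
    Let $p\in M$ satisfy $|t(p)|\geq s>0$, and assume \eqref{eq:strict} on $M\cap\{|t|\geq s/4\}$. If $U$ is an optical function on a ball about $p$ and $U\geq0$ on $M$ in that ball, then $U(p)\geq c>0$. The constant depends on $s$, $\delta$, the radius, upper and lower bounds for $|dU|$, and the area of $\partial\Omega$ within a compact subset of $N$ determined by $s$.
\end{corollary}

\begin{proof}
    The set $\cK\cap\{|t|\geq s/4\}$ is compact in $N$. Apply Lemma \ref{lem:volume} and Proposition \ref{prop:interior} with $h=\pm t-s/4$ and every $z_0$. This bounds $a$ on $M\cap\{|t|\geq s/2\}$. Hence $|\nabla^MU|=|dU(n)|\geq c$ on a ball in $M$ of definite size about $p$. Following $-\nabla^MU$ from $p$ lowers $U$ by a definite amount.
\end{proof}

\section{Compact Dirichlet problems and boundary estimates}\label{sec:dirichlet}

\begin{proposition}\label{prop:dirichlet}
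    Suppose that $\partial\Omega$ is untrapped, that \eqref{eq:strict} holds on $\cK_\Omega$, and that $\cN$ satisfies Definition \ref{def:screened} for $g$. For every $\varphi\in C^\infty(\Omega)$ there is an extremal graph over $\Omega$ with $u=\varphi$ on $\partial\Omega$.
\end{proposition}

The proof is a degree argument, for which we need the following compactness statement.

\begin{lemma}\label{lem:apriori}
    Under these hypotheses, no solution touches $\partial\cN$. The solutions satisfy a uniform bound for $a$ and uniform bounds for $(f,u)$ in every $C^k(\Omega)$. The bounds are uniform over compact families of metrics and boundary data satisfying the hypotheses.
\end{lemma}

\begin{proof}
    Since $z$ is harmonic, $|u|\leq\max|\varphi|$. The sum of any two principal curvatures of $\partial\cN$ is negative, and hence so is the sum of any three principal curvatures of $\partial\cN\times\R$. Let $\sigma$ be the signed time distance from $\partial\cN$, negative inside. At a point of contact, $\sigma|_G$ would have an interior maximum with $\Delta\sigma=-\dvg_{TG}n>0$, which is impossible.

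    \emph{The gradient at the boundary.} Let $d$ be the signed $\gamma_0$-distance to $\partial\Omega$, positive in $\Omega$. Near $\partial\Omega$, let $U_\pm$ be the optical functions with $U_\pm=d$ and $\partial_tU_\pm=\mp1$ on $\{t=0\}$, and let $U$ be either one. For small $s$, on $\cK_\Omega\cap\{d\leq2s\}$ we have $|t|\leq Cd$. We also have $U\geq0$ there, since points of $\{d\geq0,\ U<0\}$ are timelike related to $\partial\Omega$, and $\Box U\leq-c$, since $\partial\Omega$ is untrapped.

    Consider $F=U-\eps(d+mt^2)$ on $G\cap\{d\leq s\}$, where $s$ is so small that $m|t|\leq1$. At a critical point of $F$ we have $|\nabla U|\leq C\eps\Lambda$, so \eqref{eq:optical} gives
    \[
        \Delta F\leq-c+C\eps\Lambda^2-2\eps m|\nabla t|^2.
    \]
    By \eqref{eq:tilt}, this is negative if we first fix $m$ large, then fix $s$, and then take $\eps$ small. On $\partial G$ we have $F=0$. On $\{d=s\}$, either $|t|\leq s/2$ and $U\geq s/4$, or Corollary \ref{cor:gap} applies. In both cases $F\geq0$ for small $\eps$. Thus $U_\pm\geq\eps d$ on $M\cap\{d\leq s\}$, and so $|df|_{\gamma_0}\leq1-\eps$ on $\partial\Omega$.

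    Now take $s'<\eps s$ and $m'\geq1/s'$. On $G\cap\{d\leq s,\ U\leq s'\}$, consider
    \[
        F=\log(1+m'U)-mt^2\pm(z-\varphi).
    \]
    Set $\mu=m'/(1+m'U)\geq1/(2s')$. If $m$ is large and $s'$ is so small that $m|t|\leq1$, then
    \[
        \Delta F\leq-c\mu+C\Lambda\mu|\nabla U|-\mu^2|\nabla U|^2+C\Lambda^2-2m|\nabla t|^2\leq-c\mu+C.
    \]
    This is negative for small $s'$, and $F\geq0$ on the boundary of the region for large $m'$. Hence $|u-\varphi|\leq m'U\leq Cd$ there. We have shown that $a/b\leq C$ on $\partial G$.

    \emph{The global gradient.} Take $h=t$ in Lemma \ref{lem:identities}, and let $W=me^{m_0t}+m'z^2$, where $m_0$ is fixed so that $\Delta e^{m_0t}\geq c\Lambda^2-C$. Suppose that the largest value of the two functions $e^Wv_\pm/b$ is attained at an interior point, say with the upper sign. There $v_-\leq v_+$, so $y_+\leq|\chi_+|^2$. By \eqref{eq:jacobi}, \eqref{eq:boost}, and \eqref{eq:strict-product},
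    \[
        0\geq\Delta W+\dvg\phi_+-\dvg\beta_+\geq\Delta W-C\Lambda^2\geq\Lambda^2+2m'|\nabla z|^2-Cm,
    \]
    provided $m$ is large. If $m'\geq Cm$, then $\Lambda\leq C$ and $b\geq\frac12$ at this point. Since $v_-\geq cb$ and $v_+v_-\leq C\Lambda^2$, the maximum is bounded. Thus $a/b\leq C$ on $G$, which bounds both $a$ and $|\nabla^Mu|$.

    \emph{Higher derivatives.} In local coordinates, $\mathbf u=(f,u)$ solves a system
    \begin{equation}\label{eq:system}
        g_G^{ij}(x,\mathbf u,\partial\mathbf u)\,\partial_{ij}\mathbf u=\mathbf B(x,\mathbf u,\partial\mathbf u),
    \end{equation}
    where $g_G$ is the induced metric. It is now uniformly elliptic with bounded right side. Lemmas \ref{lem:ssy} and \ref{lem:regularity}(b), on balls of radius $cd$, give $|\partial^2\mathbf u|\leq C/d$. Apply Krylov's boundary estimate \cite[Theorem~9.31]{GT} to each component. For some $\vartheta>0$, it bounds $\partial\mathbf u|_{\partial\Omega}$ in $C^\vartheta$, and it shows that $\mathbf u$ differs from its first order Taylor polynomial at $x_0\in\partial\Omega$ by at most $C|x-x_0|^{1+\vartheta}$. Interpolation gives $|\partial\mathbf u(x)-\partial\mathbf u(x_0)|\leq Cd(x)^{\vartheta/2}$ when $x_0$ is nearest to $x$. Treating the cases $|x-y|\leq d(x)^2$ and $|x-y|>d(x)^2$ separately, we get a global $C^{1,\vartheta/4}$ bound. Schauder estimates give the rest.
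\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dirichlet}]
    The system \eqref{eq:system} defines a smooth Fredholm map of index zero into $C^{\vartheta}$. Its domain is the open set of pairs $(f,u)\in C^{2,\vartheta}$ with the given boundary values for which $M$ is spacelike and lies in the interior of $\cN$. By Lemma \ref{lem:apriori}, its zero set is compact along any compact homotopy of admissible data. Hence its degree modulo two \cite{Smale} is defined and invariant. We deform to a problem with exactly one solution, which is nondegenerate.

    First deform $\varphi$ to $0$. Then $u=0$, and $M$ is a maximal hypersurface. Choose a $C^1$-small function $f_0$, vanishing to first order on $\partial\Omega$, whose graph $M_0$ has zero mean curvature along $\partial\Omega$. This only prescribes the second normal derivative of $f_0$. Then $t_0=t-f_0$ is a uniform time function on $\cK_\Omega$, and $t_0\,dt_0(n)>0$ for the outward normal on $\partial\cN\cap\cK_\Omega$. Let $n_0$ be the future unit normal of the level sets of $t_0$.

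    Replacing $g$ by $e^{-2\psi}g$ changes the null Ricci curvature to
    \begin{equation}\label{eq:conformal}
        \Ric(k,k)+2\Hess\psi(k,k)+2d\psi(k)^2.
    \end{equation}
    It changes the divergence of a unit normal $n$ on a $j$-plane $P$ to $e^\psi(\dvg_Pn-j\,d\psi(n))$. Define $\mu\in C^\infty(\Omega)$ by $3\mu\,dt_0(n_0)=\dvg n_0$ on $M_0$, so that $\mu=0$ on $\partial\Omega$, and take
    \[
        \psi=\lambda\cosh(mt_0)+\lambda'\mu t_0.
    \]
    Here $m$ is so large that $\Hess\cosh(mt_0)$ is positive on null vectors over $\cK_\Omega$. First increase $\lambda$ from $0$ to a large value with $\lambda'=0$, and then increase $\lambda'$ to $1$. Condition \eqref{eq:strict} and the convexity of $\partial\cN$ persist. The surface $\partial\Omega$ stays untrapped because $d\psi=0$ there.

    In the final metric, the mean curvature of the level sets of $t_0$ on $\cK_\Omega$ is
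    \[
        e^\psi\bigl(O(|t_0|)-3\lambda m\sinh(mt_0)\,dt_0(n_0)\bigr).
    \]
    For large $\lambda$ it has the sign of $-t_0$, and its derivative in the direction $n_0$ is negative on $M_0$. The maximum principle for $t_0$ shows that $M_0$ is the only solution. The linearization at $(f_0,0)$ splits into the Laplacian and the Jacobi operator of $M_0$. The lapse of $t_0$ is a positive strict supersolution of the latter, so neither has a Dirichlet kernel. The degree is therefore one.
\end{proof}

\section{Barriers at conformal infinity}\label{sec:barriers}

We return to the given metric $g$ and perturb it so that Proposition \ref{prop:dirichlet} applies. Let $\tau=t/\rho$, which is bounded on $\cK\cap N$. The conformal change formula
\begin{equation}\label{eq:hessian}
    \Hess_gF=\Hess_{\gb}F+\rho^{-1}(d\rho\otimes dF+dF\otimes d\rho)-\rho\,\gb(d\rho,dF)\,g
\end{equation}
gives, on $\cK\cap N$,
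\begin{equation}\label{eq:models}
    \Hess t=O(\rho),\qquad\Hess\tau=\tau g+O(\rho),\qquad\Hess\log\rho=(d\log\rho)^2-g+O(\rho).
\end{equation}
The curvature tensor differs by $O(\rho)$ from that of constant curvature $-1$. In the compact case these statements hold trivially, because $\rho$ is bounded below. In both cases $dt/\rho=d\tau+\tau\,d\log\rho$.

\begin{lemma}\label{lem:convex}
    There is a function $\psi$, bounded with all its $\gh$-derivatives near $\cK\cap N$, such that $\Hess\psi(k,k)\geq d\tau(k)^2+\rho|k|^2$ for null vectors $k$ over $\cK\cap N$.
\end{lemma}

\begin{proof}
    Take $\psi=\tau^2+m'\rho+m^{-1}\cosh(mt)$, and let $|k|=1$. Then $dt(k)^2=\rho^2/2$, so $d\tau(k)^2+d\log\rho(k)^2\geq c$. The last term of $\psi$ contributes at least
    \[
        \cosh(mt)\bigl(\tfrac12m\rho^2-C\rho\bigr)\geq\tfrac14m\rho^2-C'\rho,
    \]
    where $C'$ is independent of $m$ because $\cosh(mt)$ is bounded when $m\rho\leq4C$. By \eqref{eq:models},
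    \[
        \Hess\psi(k,k)\geq d\tau(k)^2+c\min\{1,m'\rho\}-C\rho+\bigl(\tfrac14m-Cm'\bigr)\rho^2.
    \]
    A large $m'$ handles $\rho\leq1/m'$, and then a large $m$ handles $\rho\geq1/m'$.
\end{proof}

For small $\delta>0$, let $g_\delta=e^{-2\delta\psi}g$. By \eqref{eq:conformal},
\begin{equation}\label{eq:ricci-delta}
    \Ric_{g_\delta}(k,k)\geq2\delta\bigl(d\tau(k)^2+\rho|k|^2\bigr)\qquad\text{on }\cK\cap N.
\end{equation}
The Hessian of a function $F$ changes by $O(\delta|dF|)$, and $\cN$ still satisfies Definition \ref{def:screened}.

In the compact case let $\Omega_j=\Sb$, and let $\varphi_j$ equal $\pm1$ on $\partial_\pm S$. In the asymptotic case let $\Omega_j=\{\rho(0,\cdot)\geq1/j\}$. By \eqref{eq:models}, the mean curvature vector of $\partial\Omega_j$ is then $2\overline\nabla\log\rho+O(\rho+\delta)$, so $\partial\Omega_j$ is untrapped for large $j$. Choose smooth $\varphi_j:\Sb\to[-1,1]$ such that each interior point of $A$ has a neighborhood on which $\varphi_j=-1$ for all large $j$, and each point of $\partial S\setminus A$ has one on which $\varphi_j=1$ for all large $j$.

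In both cases, Proposition \ref{prop:dirichlet} gives $g_\delta$-extremal graphs $G_j$ over $\Omega_j$, with slices $M_j$ and height functions $u_j$, such that $u_j=L_j\varphi_j$ on $\partial\Omega_j$. We take $L_j\to\infty$ fast enough. Then, by Lemma \ref{lem:volume}, there are heights $z_j$ with
\begin{equation}\label{eq:height}
    |z_j|\leq\tfrac12L_j,\qquad\int_{G_j\cap\{|z-z_j|<2\}}b\leq\frac1j.
\end{equation}

Wood's barriers \cite{Wood} are bounded by level sets of a boundary function divided by $\rho$. Those below are similar, with an extra multiple of $t^2$ to control nearly null tangent planes.

\begin{lemma}\label{lem:barriers}
    In the asymptotic case the following hold for large $j$.
    \begin{enumerate}[label=\textup{(\alph*)}]
        \item Each interior point of $A$ has a neighborhood in $\Sb$, independent of $\delta$ and $j$, on whose intersection with $\Omega_j$ we have $u_j<z_j$. Each point of $\partial S\setminus A$ has such a neighborhood with $u_j>z_j$.
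        \item There is $\eps_\delta>0$, independent of $j$, such that $|\tau|\leq1-\eps_\delta$ on $M_j\cap\{\rho\leq\eps_\delta\}$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Let $F$ be smooth on a subset of $\overline N$, with bounded differential in the compactification. The analogue of \eqref{eq:hessian} for $g_\delta$ gives, on $G_j$,
    \begin{equation}\label{eq:critical}
        \Delta F=\tr_{TG_j}\Hess_{\gb}F-\mu\rho\bigl(\gb(d\rho,dF)+O(\delta)\bigr)+O(\Lambda|\nabla F|),
    \end{equation}
    where $\mu=(3-|\nabla z|^2)e^{2\delta\psi}\in[1,4]$. For a fixed smooth function the first term is $O(\rho^2\Lambda^2)$. For $mt^2$ it is at least $\rho^2((cm-C)\Lambda^2-Cm)$ wherever $m|t|\leq1$. We fix $m$ large and then work in a thin collar $\{\rho\leq\rho_1\}$.

    For (a), let $y$ be interior to $A$. Choose a smooth $\zeta:\Sb\to[0,2]$ which vanishes near $y$ and satisfies $\zeta\geq1+\varphi_j$ for large $j$. For small $\eps$, set
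    \[
        F=F_0+\eps(1+z/L_j),\qquad F_0=mt^2-\rho-\eps\zeta.
    \]
    Then $F<0$ on $\partial G_j$ and on $G_j\cap\{\rho=\rho_1\}$. At a critical point of $F$ we have $|\nabla F_0|\leq1/L_j$, so
    \[
        \Delta F=\Delta F_0\geq\rho^2(\Lambda^2-Cm)+\tfrac12\rho-C\Lambda/L_j.
    \]
    This is positive if $L_j$ is large in terms of the minimum of $\rho$ on $\cK_{\Omega_j}$. Hence $F<0$ in the collar, and $1+u_j/L_j\leq\zeta+\rho/\eps<\frac12$ near $y$. The other assertion follows by reversing $z$.

    For (b), let $U_\pm$ be the optical functions of $\gb$ near $\partial S$, in a smooth extension of $\overline N$, which equal $\rho$ on $\{t=0\}$. On $\cK$ they are nonnegative, and $U_\pm=\rho\mp t+O(\rho^2)$. Let $U$ be either one, and set $F=U-\eps(\rho+mt^2)$ with $\eps$ small. At a critical point of $F$ we have $|\nabla U|\leq C\eps\rho\Lambda$, while $|dU|\simeq\rho$. Lemma \ref{lem:algebra}(b), applied to $\Hess_{\gb}U$, and \eqref{eq:critical} give
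    \[
        \Delta F\leq C\rho^2(1+\eps\Lambda^2)-\eps\rho^2\bigl((cm-C)\Lambda^2-Cm\bigr)-\tfrac12\rho<0.
    \]
    Note that $m$ and $\rho_1$ do not depend on $\eps$. On $\partial G_j$ we have $F>0$. On $\{\rho=\rho_1\}$, either $|t|\leq\rho_1/2$ and $U\geq\rho_1/4$, or Corollary \ref{cor:gap} bounds $U$ below independently of $j$. So $F\geq0$ in the collar for some $\eps=\eps(\delta)$. Thus $|\tau|\leq1-\eps+C\rho$ there.
\end{proof}

\begin{corollary}\label{cor:uniform}
    There is a constant $C_\delta$ such that, over any compact subset of $N$ and for all large $j$, the points of $G_j\cap\{|z-z_j|\leq1\}$ satisfy $Q\leq C_\delta$ and have distance at least $1/C_\delta$ from $\partial G_j$.
\end{corollary}

\begin{proof}
    We apply Proposition \ref{prop:interior} near a point $p$, using Lemma \ref{lem:volume} and \eqref{eq:ricci-delta}. In the compact case take $h=t+C$; the slab misses $\partial G_j$ by \eqref{eq:height}.

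    In the asymptotic case, $g(d\tau,d\tau)=\tau^2-1+O(\rho)$. By Lemma \ref{lem:barriers}(b), on the part of $M_j$ where $\rho$ is small, $\tau$ is a uniform time function and the strict null energy condition holds uniformly. Let $d_p$ be a smoothing of the $\gh$-distance from $p$ with bounded derivatives, and take $h=\tau+2-\eps d_p$ with $\eps=\eps(\delta)$ small. The set $\cK\cap\{h\geq0\}$ has bounded diameter. It lies in the region of small $\rho$ if $\rho(p)\leq\rho_2(\delta)$, and it is far from $\partial\Omega_j$ for large $j$. If instead $\rho(p)\geq\rho_2$, take $h=\pm t+\eps(\rho-\rho_2/2)$, with the sign of $t(p)$. Then $\cK\cap\{h\geq0\}$ is a fixed compact subset of $N$.
\end{proof}

\section{Passage to the limit}\label{sec:limit}

We first let $j\to\infty$ and then $\delta\to0$. Smooth convergence of submanifolds means that locally they consist of boundedly many graphs, each of which converges smoothly. Local bounds for volume, tilt, and all derivatives give subsequential convergence in this sense to a proper immersion.

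\begin{proposition}\label{prop:delta}
    Along a subsequence, the surfaces $\{u_j=z_j\}\subset M_j$ converge smoothly to a complete, properly immersed, $g_\delta$-extremal surface $\Sigma_\delta$ in $\cK\cap N$, and $|\nabla z|\to1$ locally uniformly on them. The local area bounds for $\Sigma_\delta$ do not depend on $\delta$. On any surface mapped to $\Sigma_\delta$ by a local isometry,
    \begin{equation}\label{eq:surface-stability}
        \int(2q^++\kappa-3)\eta^2\leq\int|\nabla\eta|^2
    \end{equation}
    for compactly supported $\eta$, where $q^+=\max\{q,0\}$.
\end{proposition}

\begin{proof}
    By Corollary \ref{cor:uniform} and Lemmas \ref{lem:volume} and \ref{lem:regularity}(a), the translates of $G_j$ by $-z_j$ subconverge smoothly in $\{|z|<1\}$, together with $\ell_\pm$ and $\beta_\pm$. Since $|\nabla\log b|\leq C_\delta$, \eqref{eq:height} forces $b\to0$. So $\partial_z$ is tangent to the limit, which is therefore a product $\Sigma_\delta\times(-1,1)$. The area bounds come from Lemma \ref{lem:volume}. Since the tilt is bounded and the immersion is proper, $\Sigma_\delta$ is complete.

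    In the limit $\ell_\pm$ are null vectors of $N$, so $V\geq2q^++\kappa$. By \eqref{eq:jacobi}, the field $\beta=\frac12(\beta_++\beta_-)$ satisfies $\dvg\beta+|\beta|^2+2q^++\kappa\leq0$. This inequality pulls back under local isometries, and $q$, $\kappa$ do not depend on $z$. Testing with the square of $\eta\cos(\pi z/2)$ gives \eqref{eq:surface-stability}, because $\pi^2/4<3$.
\end{proof}

The constants $C_\delta$ need not stay bounded as $\delta\to0$. We replace them using the conformal structure of $\Sigma_\delta$. In the next two statements all constants are independent of the small parameter $\delta$. We write $K$ for the Gauss curvature and $K^-=\max\{-K,0\}$.

\begin{lemma}\label{lem:hardy}
    On any surface mapped to $\Sigma_\delta$ by a local isometry,
    \begin{equation}\label{eq:hardy}
        \int(\Lambda^2+K^-)\eta^2\leq C\int(|\nabla\eta|^2+\eta^2).
    \end{equation}
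    If $r\leq1$ and $B_r(x)$ has compact closure, then $|B_s(x)|\leq Cs^2$ and $\int_{B_s(x)}|K|\leq C$ for $s\leq cr$.
\end{lemma}

\begin{proof}
    Let $\Phi_m=m^{-1}\cosh(mt)$. Then $\Delta\Phi_m\geq\cosh(mt)\bigl((cm\rho^2-C\rho)\Lambda^2-Cm\bigr)$. Treating the regions where $m\rho$ is large and bounded separately, as in Lemma \ref{lem:convex}, we get
    \begin{equation}\label{eq:absorb}
        \rho\Lambda^2\leq\Delta\Phi_m+Cm^{-1}\Lambda^2+C(m).
    \end{equation}
    By \eqref{eq:models},
    \[
        \Delta(\tau^2+\log\rho)\geq2|\nabla\tau|^2+|\nabla\log\rho|^2-C-C(\rho+\delta)\Lambda^2\geq c\Lambda^2-C-C(\rho+\delta)\Lambda^2.
    \]
    For large $m$, the function $\tau^2+\log\rho+C\Phi_m$ thus has Laplacian at least $c\Lambda^2-C$ and gradient $O(\Lambda)$. Integration by parts gives the bound for $\Lambda^2$ in \eqref{eq:hardy}.

    The Gauss equation is $K=\overline K-q$, where $\overline K$ is the ambient sectional curvature. By Lemma \ref{lem:algebra}(a), $|\overline K|+|\kappa|\leq C+C(\rho+\delta)\Lambda^2$. So \eqref{eq:surface-stability} gives
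    \[
        \int K^-\eta^2\leq\tfrac12\int|\nabla\eta|^2+C\int\bigl(1+(\rho+\delta)\Lambda^2\bigr)\eta^2,
    \]
    which completes \eqref{eq:hardy}. Now insert \eqref{eq:absorb} with a larger $m$, and use \eqref{eq:hardy} for the term $C(m^{-1}+\delta)\Lambda^2$. We obtain a bounded function $\Phi$ with
    \[
        0\leq\int|\nabla\eta|^2+(K+\Delta\Phi+C)\eta^2.
    \]
    The measure $(K+\Delta\Phi)\,dA$ is the curvature measure of the uniformly equivalent metric obtained by multiplying by $e^{-2\Phi}$.

    The rest is the argument of \cite{CM,Castillon}. On any surface, the length of the boundary of a relatively compact ball $B_s$ has distributional derivative at most $4\pi-\int_{B_s}K$. For $\eta=(1-d(x,\cdot)/s)^+$, two integrations by parts give
    \[
        \int K\eta^2\leq4\pi-2s^{-2}|B_s|,\qquad\text{while}\qquad\int|\nabla\eta|^2=s^{-2}|B_s|.
    \]
    In the conformal metric this yields $|B_s|\leq8\pi s^2$ for small $s$, which proves the area bound. In the original metric it yields $\int K\eta^2\leq4\pi$. Together with \eqref{eq:hardy}, this bounds $\int_{B_{s/2}}|K|$.
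\end{proof}

\begin{proposition}\label{prop:surface}
    The surfaces $\Sigma_\delta$ have uniformly bounded tilt. Each of their points has a neighborhood which is a graph of fixed $\gh$-size with uniform $C^k$ bounds for every $k$.
\end{proposition}

\begin{proof}
    Let $\DD_s\subset\mathbb C$ be the disk of radius $s$. A conformal immersion of a disk into $\Sigma_\delta$ gives a harmonic map $X$ into $(N,g_\delta)$, with induced metric $\lambda^2|dw|^2$ and $|dX|\simeq\lambda\Lambda$. In charts of bounded geometry its Euclidean Laplacian is quadratic in $dX$, so a bound for $|dX|$ gives interior bounds for all derivatives.

    We claim that there are $r$ and $C$ such that $|dX(0)|\leq C$ for every conformal immersion of $\DD_1$ into a ball $B_r(x)\subseteq\Sigma_\delta$. If not, Brody's reparametrization \cite{Brody} gives conformal immersions of disks exhausting $\mathbb C$ into balls of radii $r_i\to0$, with $|dX_i|\leq2$ and $|dX_i(0)|=1$. We must have $\lambda_i\to0$ locally uniformly. Otherwise, along a subsequence, $X_i$ would be injective with $\lambda_i\geq c$ on a disk of fixed size, contrary to $|B_{r_i}|\leq Cr_i^2$. Then \eqref{eq:hardy} gives $\int_{\mathbb C}|dX_i|^2\eta^2\leq C\int_{\mathbb C}|d\eta|^2+o(1)$. A logarithmic cutoff makes the right side arbitrarily small, whereas $|dX_i|\geq\frac12$ on a fixed disk about $0$. This proves the claim.

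    By the claim, the universal cover of $B_r(x)$ is conformally $\DD_1$. Choose the covering so that $0$ lies over $x$. All derivatives of $X$ are then uniformly bounded on $\DD_{1/2}$, and it remains to show that $\lambda(0)\geq c$.

    Intrinsic balls about $0$ of radius less than $r$ are relatively compact in $\DD_1$, so Lemma \ref{lem:hardy} applies. Since $\lambda\leq C$ on $\DD_{1/2}$, there is a fixed $s$ with $\int_{\DD_s}|K|\,dA\leq C$. By the area bound, the intrinsic ball of radius $\eps$ about $0$ has capacity $O(1/|\log\eps|)$ in $\DD_1$. A continuum joining $0$ to $\partial\DD_{s/2}$ has capacity at least $c(s)$, so for a fixed small $\eps$ this ball lies in $\DD_{s/2}$. Hence $\lambda\geq c$ somewhere in $\DD_{s/2}$, and so on a disk of fixed size.

    The Euclidean Laplacian of $\log\lambda$ is $-K\lambda^2$. On $\DD_s$, write $\log\lambda$ as the logarithmic potential of this measure of bounded mass plus a harmonic function. The latter is locally bounded above, and its mean over a disk of fixed size is bounded below. By Harnack's inequality it is locally bounded. Consequently the mean $l(\sigma)$ of $\log\lambda$ over $\partial\DD_\sigma$ is bounded below for each fixed $\sigma<s$.

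    By \eqref{eq:hardy} and a logarithmic cutoff, there is a fixed $\sigma_0<s$ with $\int_{\DD_{\sigma_0}}K^-\,dA\leq\pi$. For $\sigma\leq\sigma_0$ we get $\sigma l'(\sigma)\leq\frac12$, and so $e^{l(\sigma)}\geq c\sqrt\sigma$. On the other hand, $\lambda^2\geq0$ has bounded second derivatives, so $\lambda$ is uniformly Lipschitz near $0$. Thus $c\sqrt\sigma\leq\lambda(0)+C\sigma$, and a fixed small $\sigma$ gives $\lambda(0)\geq c$.
\end{proof}

We can now take $\delta_i\to0$ so that $\Sigma_{\delta_i}$ converges smoothly to a properly immersed $g$-extremal surface $\Sigma_0$ of bounded tilt. Choose a diagonal sequence of graphs, and relabel their slices, height functions, levels, and vector fields \eqref{eq:flow} as $M_i$, $u_i$, $z_i$, and $Y_i$. We arrange that $\Sigma_i=\{u_i=z_i\}$ converges smoothly to $\Sigma_0$, with $|Y_i|\to1$ locally uniformly on $\Sigma_i$. The slices, extended by $t=0$, are uniformly Lipschitz graphs. So we may assume that they converge uniformly to a slice $M\subseteq\cK$, which contains $\Sigma_0$.

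\begin{lemma}\label{lem:embedded}
    The image of $\Sigma_0$ is a properly embedded surface, covered with locally constant multiplicity.
\end{lemma}

\begin{proof}
    We show that two sheets $\Sigma'$, $\Sigma''$ through a point $p$ agree near $p$. Their projections are smooth surfaces, because $\partial_t$ is timelike. Since $\pi(\Sigma_i)$ is embedded, $\pi(\Sigma'')$ lies weakly on one side of $\pi(\Sigma')$. Near $p$, choose optical functions $U_\pm$ vanishing on the two null hypersurfaces through $\Sigma'$, with signs such that $\{U_+>0,\ U_->0\}$ is the spacelike wedge on that side. As $M$ is achronal, $\Sigma''$ lies in the closure of this wedge.

    The generators of the face $\{U_+=0,\ U_-\geq0\}$ leave $\Sigma'$ in the direction $\overline\nabla U_+$ with zero expansion. By the Raychaudhuri equation and the null energy condition, $\Box U_+\leq0$ on this face. Hence $\Box U_+\leq CU_+$ in the wedge, and \eqref{eq:optical} gives $\Delta U_+\leq C(U_++|\nabla U_+|)$ on $\Sigma''$. By the strong maximum principle, $U_+=0$ on $\Sigma''$ near $p$. The same holds for $U_-$.
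\end{proof}

Let $\Sigma$ be the union of the components of odd multiplicity. After passing to a subsequence, the projections of $E_i=\{u_i\leq z_i\}\subseteq M_i$ converge locally in measure to the projection of a closed region $E\subseteq M\cap N$. Away from $\partial S$, the relative boundary of $E$ is $\Sigma$.

\begin{proof}[Proof of Theorem \ref{thm:asymptotic}]
    The surface $\Sigma$ is properly embedded and extremal, and it is complete because its tilt is bounded. This is (a).

    By Lemma \ref{lem:barriers}(a), $E$ contains all points of $M\cap N$ near an interior point of $A$, and none near a point of $\partial S\setminus A$. As $A$ is the closure of its interior, $\partial_\infty E=A$ and $\partial_\infty\Sigma\subseteq\partial A$. A half-ball in $S$ about a point of $\partial A$ is connected and meets both $\pi(E)$ and its complement, so it meets $\pi(\Sigma)$. This proves (b).

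    For (c), identify subsets of slices with their projections. Let $E'$ be a competitor. Choose a smooth domain $O\Subset S$ which contains the closure of $E\triangle E'$ and whose boundary is transverse to $\Sigma_0$. The area of $\partial O\cap(E_i\triangle E')$ tends to zero. Since $Y_i$ is divergence free, normal to $\Sigma_i$, and of length less than one,
    \[
        \int_{\Sigma_i\cap O}|Y_i|\leq|\partial E'\cap O|_{M_i}+o(1),
    \]
    where the subscript indicates the slice in which area is computed. The lower limit of the left side is at least $|\Sigma\cap O|$. On the fixed surface $\partial E'\cap O$, the area element induced by a graph $t=f$ is $\rho^{-2}(1-|df|^2)^{1/2}$ times that of $\gamma_f$, where $df$ is the tangential differential. It is continuous in $f$ and concave in $df$. Area is therefore upper semicontinuous under uniform convergence of slices, and $|\Sigma\cap O|\leq|\partial E'\cap O|_M$.
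\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
    We first check that a closed extremal surface $\Sigma'\subseteq\cD$ is not causally related to $\partial S$. It cannot touch $\partial S$, by \eqref{eq:optical} for the optical functions in the proof of Lemma \ref{lem:apriori}. Suppose that a causal curve, say future directed, runs from $\partial S$ to $\Sigma'$. No timelike curve does so. Hence it is a null geodesic, normal to both surfaces, which leaves $\partial S$ inward and has no interior focal points of either surface. At an interior point, the null hypersurface from $\partial S$ touches the one from $\Sigma'$ from the future side, so its expansion is at least as large; see \cite{Galloway}. But by the Raychaudhuri equation the first expansion is negative and the second is nonnegative, a contradiction.

    In particular $\Sigma_0$ avoids $\partial S$. It follows that $E$ contains a neighborhood of $\partial_-S$ and misses $\partial_+S$, so $\Sigma$ separates. For a smooth spacelike slice $M'$, let $\mathfrak a(M')$ be the infimum in the statement. The flux of $Y_i$ through every separating surface in $M_i$ equals $\int_{\Sigma_i}|Y_i|$, and $g_{\delta_i}\to g$. Thus
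    \[
        |\Sigma|\leq\liminf_{i\to\infty}\mathfrak a(M_i).
    \]
    It remains to prove that $\mathfrak a(M')\leq|\Sigma'|$ for every smooth spacelike slice $M'$ and every separating extremal surface $\Sigma'$. This is Wall's focusing argument \cite[Theorem~3]{Wall}, which now applies to smooth surfaces.

    Let $\Sigma'$ bound the region $E'$ of a slice, and let $E''$ be the closed set of points of $M'$ which are causally related to $E'$. It contains all points of $M'$ over $\pi(E')$. A causal curve from $E'$ to $\partial_+S$ would lie in the slice of $E'$, by achronality, and so would cross $\Sigma'$. By the first paragraph, $E''$ therefore misses $\partial_+S$.

    A relative boundary point $x$ of $E''$ is not timelike related to $E'$. So it is joined to $E'$ by a possibly trivial null segment, which we may take to meet $E'$ only at its initial point. The rest of the segment projects outside $\pi(E')$, because the lines $I\times\{y\}$ are timelike. Hence the segment starts on $\Sigma'$, is an outward null normal there, and has no focal point before $x$. As $M'$ is acausal, the future and past outward null rays from a point of $\Sigma'$ together meet $M'$ at most once. By the Raychaudhuri equation, the resulting map from a subset of $\Sigma'$ onto $\partial E''$ has Jacobian at most one. The area formula gives $\mathcal H^2(\partial E'')\leq|\Sigma'|$. Thus $E''$ has perimeter at most $|\Sigma'|$, and approximation by smooth regions gives $\mathfrak a(M')\leq|\Sigma'|$.
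\end{proof}

\begin{remark}
    The restriction to four spacetime dimensions is essential to the proof in two places. Lemma \ref{lem:regularity} needs $\dim G<\frac72$, and Lemma \ref{lem:hardy} and Proposition \ref{prop:surface} concern surfaces. Also, Theorem \ref{thm:asymptotic} assumes no regularity of $\partial A$ and gives no expansion of $\Sigma$ there. For that reason we do not compare renormalized areas when $\partial A\neq\emptyset$, and the least area property among extremal surfaces is asserted only in Theorem \ref{thm:closed}.
\end{remark}

\end{document}
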